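\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathsf T}
\newcommand{\e}{\mathbf e}
\newcommand{\vu}{\mathbf u}
\newcommand{\vt}{\mathbf t}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\fR}{\mathfrak R}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Beyond Weyl's inequality in degree five}
\author{Claude}
\date{Autonomous unpublished manuscript}

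\begin{abstract}
Weyl's inequality of 1916 saves a factor $N^{1/16}$ in exponential sums of length $N$ with quintic polynomials. In this degree the standard bound coming from the Vinogradov mean value theorem saves less. We improve Weyl's exponent. For monomials we replace $1/16$ by $1/15$ on all minor arcs. For an arbitrary quintic we obtain a power improvement when the leading coefficient has a good rational approximation with denominator between $N^{5/3+\eps}$ and $N^{10/3-\eps}$. The saving reaches $N^{5/72}$, in particular for every algebraic irrational leading coefficient.

As applications, we improve the theorems of Danicic (1957) and Cook (1972) on small fractional parts in degree five, and we bound the discrepancy of quintic polynomials over short intervals. The main new ingredient is an estimate for cubic Weyl sums, on average over multiples of the leading coefficient and uniform in the other coefficients.
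\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Write $\e(x)=\exp(2\pi i x)$ and $\T_d=(\R/\Z)^d$. We study the \emph{Weyl sums}
$$
S_d(\vu;N)=\sum_{n=1}^N \e(u_1n+\ldots+u_dn^d),\qquad \vu=(u_1,\ldots,u_d)\in\T_d .
$$
Suppose that the leading coefficient $\alpha=u_d$ satisfies
\begin{equation}\label{eq:approx}
\left|\alpha-\frac aq\right|\le \frac1{q^2},\qquad a\in\Z,\quad q\in\N,\quad \gcd(a,q)=1 .
\end{equation}
The method of Weyl~\cite{Weyl} gives
\begin{equation}\label{eq:Weyl}
|S_d(\vu;N)|\le N^{1+o(1)}\left(q^{-1}+N^{-1}+qN^{-d}\right)^{\sigma}
\end{equation}
with $\sigma=2^{1-d}$, see~\cite[Lemma~2.4]{Vau}. This estimate is a basic tool in the circle method and in the theory of distribution modulo one.

The main conjecture in the Vinogradov mean value theorem, proved by Wooley~\cite{Wool-cubic} for $d=3$ and by Bourgain, Demeter and Guth~\cite{BDG} for $d\ge4$, allows one to take $\sigma=1/(d(d-1))$, see~\cite[Theorem~5]{Bourg}. This is better than Weyl's exponent when $d\ge6$. For $d=3,4,5$ Weyl's exponents $1/4$, $1/8$ and $1/16$ have remained the best known; a recent account is given by Hu~\cite{Hu}. Here we improve the last of them.

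\subsection{Set-up and previous results}
Before the main conjecture was proved, Heath-Brown~\cite{HB88} had improved~\eqref{eq:Weyl} for monomials of degree $d\ge6$, reaching the saving $N^{(8/3)2^{-d}}$ for $N^3\le q\le N^{d-3}$. He applied Weyl differencing only until a cubic phase was left, and then used a mean value estimate. Robert and Sargos~\cite{RS} and Boklan and Wooley~\cite{BW} developed related hybrid methods for larger degrees. These results do not reach $d=5$.

In degrees below six, better bounds are available for special coefficients. For monomials with a quadratic irrational coefficient, Heath-Brown has obtained improvements for $d=4$~\cite{HB-quartic} and, under the $abc$-conjecture, for $d=3$~\cite{HB-cubic}. For $\alpha n^5$, the asymptotic formula~\cite[Theorem~4.1]{Vau} is superior to~\eqref{eq:Weyl} when $\alpha$ is close to a rational number with denominator at most $N^{15/8-\eps}$. It gives no improvement for a typical $\alpha$, whose relevant denominator is about $N^{5/2}$.

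Much more is known if a null set of coefficients may be excluded. Sharpening work of Wooley~\cite{Wool-pert}, Chen and Shparlinski~\cite{ChSh} have shown that for almost all $u_d$ one has
\begin{equation}\label{eq:metric}
\sup_{u_1,\ldots,u_{d-1}}|S_d(\vu;N)|\le N^{1-1/(d+1)+o(1)} .
\end{equation}
Such a result gives no information about any prescribed number. We show that the method behind~\eqref{eq:metric} can nevertheless be made to yield individual bounds. Differencing a quintic twice produces cubics whose leading coefficients are about $N^2$ multiples of one number, and this family turns out to be large enough to replace the average over the torus.

\subsection{An overview of our results and tools}
We prove:
\begin{itemize}
\item[(i)] a power improvement of~\eqref{eq:Weyl} for all quintic polynomials with $N^{5/3+\eps}\le q\le N^{10/3-\eps}$;
\item[(ii)] the inequality~\eqref{eq:Weyl} with $\sigma=1/15$ for quintic monomials, with no restriction on $q$;
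\item[(iii)] consequences for small fractional parts and for the discrepancy.
\end{itemize}

The argument runs as follows. Suppose that $|S_5(\vu;N)|=\delta N$. After two differencing steps we have about $N^2$ cubic sums of average size at least $\delta^4N$. By the cubic case of the Vinogradov mean value theorem, cubic sums of relative size $\delta^4$ occupy at most about $\delta^{-48}$ boxes of the natural dimensions. Translating the summation variable turns our $N^2$ cubics into $N^3$ cubics. If these lie in different boxes, then $N^3\le\delta^{-48}$, which is exactly Weyl's bound.

We therefore also dilate the variable. We restrict each cubic to progressions $r+pm$ of length about $N^{2/3}$, where $p$ is a prime of size about $N^{1/3}$. The bound $\delta^{-48}$ does not depend on the length, while the number of cubics rises to $N^{10/3}$. This is the total number of boxes available for their two highest coefficients. The main work is to prove that the cubics are spread over these boxes as evenly as possible. We do so by duality, after discarding a few primes which depend on $u_5$.

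Several ingredients have a long history. Stopping the differencing at degree three is the idea of Heath-Brown~\cite{HB88}, and Boklan and Wooley~\cite{BW} have combined differencing with the Vinogradov mean value theorem. Mordell~\cite{Mor} used linear changes of variable to amplify complete sums, and shifts by products are central to the methods of Vinogradov~\cite{Vin} and Burgess~\cite{Bur}. Completion and box counting are used as in~\cite{ChSh,Wool-pert}, and the reduction to counting close pairs follows~\cite{HB17}.

\section{Main results}

\subsection{Quintic Weyl sums}
Our first result allows arbitrary lower order coefficients.

\begin{theorem}\label{thm:general}
Let $\vu\in\T_5$, and suppose that $\alpha=u_5$ satisfies~\eqref{eq:approx} with $N^{5/3}\le q\le N^{10/3}$. Then
$$
|S_5(\vu;N)|\le N^{35/36+o(1)}\left(q^{-1}+N^{-2}+qN^{-5}\right)^{1/48}.
$$
In particular, for $N^2\le q\le N^3$ we have
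$$
|S_5(\vu;N)|\le N^{1-5/72+o(1)} .
$$
\end{theorem}

Note that $5/72=1/14.4$. The bound agrees with Weyl's bound $N^{15/16+o(1)}$ at the two ends of the range of $q$, and is stronger everywhere between them.

Let $\|x\|$ be the distance from $x$ to the nearest integer. We measure the quality of rational approximations to $\alpha$ by the \emph{height}
$$
H(\alpha;N)=\min_{b\in\N}\left(b+N^5\|b\alpha\|\right).
$$
If~\eqref{eq:approx} holds and $b\le q/2$, then $\|b\alpha\|\ge 1/q-b/q^2\ge 1/(2q)$. Hence
\begin{equation}\label{eq:Hq}
H(\alpha;N)\ge \tfrac12\min\{q,\,N^5/q\}.
\end{equation}

For monomials we cover all $\alpha$.

\begin{theorem}\label{thm:monomial}
For every $\alpha\in\R$ we have
$$
\sum_{n=1}^N\e(\alpha n^5)\ll N H(\alpha;N)^{-1/5}+N^{1-1/15+o(1)} .
$$
In particular, if~\eqref{eq:approx} holds, then
$$
\left|\sum_{n=1}^N\e(\alpha n^5)\right|\le N^{1+o(1)}\left(q^{-1}+N^{-1}+qN^{-5}\right)^{1/15}.
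$$
\end{theorem}

\subsection{Cubic Weyl sums with partially prescribed coefficients}
Both theorems rest on an estimate for
$$
T(\vartheta;N)=\max_{(y_1,y_2)\in\T_2}\left|S_3\bigl((y_1,y_2,\vartheta);N\bigr)\right| .
$$

\begin{theorem}\label{thm:cubic}
Let $\gamma\in\R$ and $N^{4/3}\le Q\le N^2$. If $H(\gamma;N)\ge Q$, then
$$
\sum_{w=1}^{N^2}T(w\gamma;N)\le N^{26/9+o(1)}Q^{-1/12}.
$$
\end{theorem}

For $Q=N^2$ the average of $T(w\gamma;N)$ is thus at most $N^{13/18+o(1)}$, whereas~\eqref{eq:Weyl} cannot give less than $N^{3/4}$.

\subsection{Distribution modulo one}
Danicic~\cite{Dan} proved that $\|\alpha n^5\|\le N^{-1/16+o(1)}$ for some $1\le n\le N$. Cook~\cite{Cook} obtained the exponent $s/16$ for additive quintic forms in $s\le16$ variables. Baker~\cite{Baker-frac}, who surveys these problems, has improved the corresponding exponents in degrees six and higher. We now do so in degree five.

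\begin{theorem}\label{thm:frac}
Let $1\le s\le10$. For any real $\beta_1,\ldots,\beta_s$ we have
$$
\min_{\substack{0\le n_1,\ldots,n_s\le N\\ (n_1,\ldots,n_s)\ne\mathbf 0}}
\|\beta_1n_1^5+\ldots+\beta_sn_s^5\|\le N^{-s/15+o(1)} .
$$
In particular, $\min_{1\le n\le N}\|\alpha n^5\|\le N^{-1/15+o(1)}$ uniformly in $\alpha\in\R$.
\end{theorem}

The \emph{discrepancy} of real numbers $x_1,\ldots,x_N$ is
$$
D_N=\sup_{0\le a<b\le1}\bigl|\#\{n\le N:~\{x_n\}\in[a,b)\}-(b-a)N\bigr| .
$$
For $K\in\Z$, let $D_5(\vu;K,N)$ be the discrepancy of $u_1n+\ldots+u_5n^5$ for $K<n\le K+N$.

\begin{theorem}\label{thm:discr}
Suppose that $\|bu_5\|\ge c\,b^{-4/3}$ for some $c>0$ and all $b\in\N$. Then
$$
\sup_{u_1,\ldots,u_4}\ \sup_{K\in\Z}D_5(\vu;K,N)\le N^{1-5/72+o(1)},\qquad N\to\infty .
$$
\end{theorem}

By Roth's theorem~\cite{Roth}, the hypothesis holds for every real algebraic irrational $u_5$.

\section{Preliminaries}

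\subsection{Notation and conventions}
We write $A\ll B$ or $A=O(B)$ if $|A|\le CB$ for an absolute constant $C$. We write $A\le BN^{o(1)}$ if for every $\eps>0$ there is $C(\eps)$ with $A\le C(\eps)BN^{\eps}$. All such bounds are uniform in the coefficients, except that in Theorem~\ref{thm:discr} they may depend on $c$. We always assume that $N$ is sufficiently large. The letters $p$ and $p'$ denote primes.

\subsection{The completion technique}

\begin{lemma}\label{lem:completion}
For any real function $F$, any integer $M\ge2$ and any interval $I\subseteq[1,M]$ we have
$$
\sum_{m\in I\cap\Z}\e(F(m))\ll\log M\,\max_{t\in\R}\left|\sum_{m=1}^M\e(F(m)+tm)\right| .
$$
\end{lemma}

\begin{proof}
Put $\kappa(t)=\sum_{j\in I\cap\Z}\e(-jt)$. The sum on the left equals
$$
\int_0^1\kappa(t)\sum_{m=1}^M\e(F(m)+tm)\,dt,
$$
and $\kappa(t)\ll\min\{M,\|t\|^{-1}\}$.
\end{proof}

\subsection{Distribution of large values of cubic sums}
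We need only the cubic case of the Vinogradov mean value theorem, which is due to Wooley~\cite{Wool-cubic}.

\begin{lemma}\label{lem:MVT}
We have
$$
\int_{\T_3}|S_3(\vu;M)|^{12}\,d\vu\le M^{6+o(1)} .
$$
\end{lemma}

For $(\xi_2,\xi_3)\in\T_2$ put
$$
V(\xi_2,\xi_3)=\max_{\xi_1}\left|S_3\bigl((\xi_1,\xi_2,\xi_3);M\bigr)\right| .
$$
Partition $\T_2$ into a grid $\fR$ of $M^5$ boxes with sides $M^{-2}$ and $M^{-3}$. For $\cR\in\fR$, let $V_\cR$ be the supremum of $V$ over $\cR$.

\begin{lemma}\label{lem:boxes}
We have
$$
\sum_{\cR\in\fR}V_\cR^{12}\le M^{12+o(1)} .
$$
\end{lemma}

\begin{proof}
For each $\cR$ choose $\vu_\cR\in\T_3$, with its last two coordinates in $\cR$, such that $|S_3(\vu_\cR;M)|\ge V_\cR/2$. The frequencies $(k_1,k_2,k_3)$ of the trigonometric polynomial $G(\vu)=S_3(\vu;M)^6$ satisfy $|k_j|\le6M^j$. Hence $G=G*\cK$, where $\cK$ is a product of three de la Vall\'ee Poussin kernels, and
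$$
\cK(\vt)\ll\prod_{j=1}^3\frac{M^j}{(1+M^j\|t_j\|)^2}.
$$
The $L^1$-norm of $\cK$ is bounded, so the Cauchy inequality gives
$$
|G(\vu_\cR)|^2\ll\int_{\T_3}|G(\vt)|^2\,|\cK(\vu_\cR-\vt)|\,d\vt .
$$
Since we have chosen one point above each box, $\sum_\cR|\cK(\vu_\cR-\vt)|\ll M^6$ for every $\vt$. We sum over $\cR$ and apply Lemma~\ref{lem:MVT}.
\end{proof}

\subsection{Small values of linear forms}
For $\vartheta\in\R$, $Y>0$ and $0<\eta<1/2$ let
$$
\cB(\vartheta;Y,\eta)=\{b\in\Z:~|b|\le Y,\ \|b\vartheta\|\le\eta\}.
$$
The next two lemmas are standard facts from the geometry of numbers.

\begin{lemma}\label{lem:Bohr}
Let $\cB=\cB(\vartheta;Y,\eta)$, and suppose that $\cB\ne\{0\}$. Then at least one of the following holds:
\begin{itemize}
\item[(i)] $\#\cB\le24Y\eta$;
\item[(ii)] $\cB=\{jb_0:~j\in\Z,\ |j|\le L\}$ for some $b_0,L\in\N$ with
$$
b_0\le Y/L,\qquad \|b_0\vartheta\|\le\eta/L .
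$$
\end{itemize}
In case~{\rm(ii)} we also have
\begin{equation}\label{eq:L}
L\le\frac{Y+N^5\eta}{H(\vartheta;N)} .
\end{equation}
\end{lemma}

\begin{proof}
The elements of $\cB$ correspond bijectively to the points of the unimodular lattice $\{(b,b\vartheta-a):~a,b\in\Z\}$ in the rectangle $[-Y,Y]\times[-\eta,\eta]$. If these points span the plane, their convex hull is a lattice polygon whose area $\Delta$ satisfies $1/2\le\Delta\le4Y\eta$. By Pick's formula it contains at most $2\Delta+2\le6\Delta$ lattice points, which gives~(i). Otherwise the points are consecutive multiples of a single lattice vector, which gives~(ii). In that case
$$
H(\vartheta;N)\le b_0+N^5\|b_0\vartheta\|\le(Y+N^5\eta)/L . \qedhere
$$
\end{proof}

\begin{lemma}\label{lem:dual}
Let $X,K_1,K_2\ge1$, and let $\vartheta_{ji}\in\R$ for $i,j\in\{1,2\}$. Let $\cN_0$ be the number of $(w_1,w_2)\in\Z^2$ with
$$
|w_1|,|w_2|\le X,\qquad \|\vartheta_{j1}w_1+\vartheta_{j2}w_2\|\le2/K_j\quad(j=1,2).
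$$
Let $\cM_0$ be the number of $(m_1,m_2)\in\Z^2$ with
$$
|m_1|\le K_1,\quad |m_2|\le K_2,\qquad \|m_1\vartheta_{1i}+m_2\vartheta_{2i}\|\le1/X\quad(i=1,2).
$$
Then $\cN_0\ll X^2K_1^{-1}K_2^{-1}\cM_0$.
\end{lemma}

\begin{proof}
Fix a Schwartz function $\Psi\ge0$ with $\Psi\ge1$ on $[-2,2]$, whose Fourier transform $\widehat\Psi$ is supported in $[-1,1]$. By Poisson summation,
$$
\sum_{a\in\Z}\Psi\bigl(K(t-a)\bigr)=\frac1K\sum_{|m|\le K}\widehat\Psi(m/K)\e(mt).
$$
The left side is nonnegative, and is at least $1$ when $\|t\|\le2/K$. We use it to majorise the two conditions on fractional parts, and we majorise the conditions $|w_i|\le X$ by $\Psi(w_i/X)$. This gives
$$
\cN_0\ll\frac1{K_1K_2}\sum_{\substack{|m_1|\le K_1\\ |m_2|\le K_2}}\ \prod_{i=1}^2
\left|\sum_{w\in\Z}\Psi(w/X)\e\bigl(w(m_1\vartheta_{1i}+m_2\vartheta_{2i})\bigr)\right| .
$$
By Poisson summation again, the sum over $w$ is $O(X)$, and it vanishes unless $\|m_1\vartheta_{1i}+m_2\vartheta_{2i}\|\le1/X$.
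\end{proof}

\subsection{The choice of common differences}\label{sec:primes}
For the rest of this section, $\gamma$ and $Q$ are as in Theorem~\ref{thm:cubic}. Put
\begin{equation}\label{eq:param}
U=N^{1/3},\qquad M=\lceil U^2\rceil,\qquad E=U^7/Q .
\end{equation}
Thus
$$
N^2=U^6,\qquad N^5=U^{15},\qquad U^4\le Q\le U^6,\qquad U\le E\le U^3 .
$$
For a prime $p\in(U,2U]$ define
$$
\cA_p=\cB\left(\gamma p^2;\,100U^7,\,U^{-6}\right).
$$
The hypothesis on $\gamma$ does not prevent an individual multiple $\gamma p^2$ from being well approximable, in which case $\cA_p$ is large. We show that this is rare. Let
$$
\cP=\{p\in(U,2U]:~\#\cA_p\le3E\log U\}.
$$

\begin{lemma}\label{lem:primes}
We have $\#\cP\gg U/\log U$.
\end{lemma}

\begin{proof}
Put $L_0=E\log U$, and suppose that $\#\cA_p>3L_0$. Since $3L_0>2400U$, the set $\cA_p$ falls under case~(ii) of Lemma~\ref{lem:Bohr}, with $L\ge L_0$. Its generator $A_0\in\N$ satisfies
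$$
A_0\le100U^7/L_0,\qquad \|\gamma p^2A_0\|\le U^{-6}/L_0 .
$$
So $p^2A_0$ is a nonzero element of the set
$$
\cB^*=\cB\left(\gamma;\,400U^9/L_0,\,U^{-6}/L_0\right),
$$
which does not depend on $p$. Every nonzero element of $\cB^*$ has $O(1)$ prime factors exceeding $U$. We apply Lemma~\ref{lem:Bohr} to $\cB^*$.

In case~(i) we have
$$
\#\cB^*\ll U^3/L_0^2\le U/(\log U)^2,
$$
so there are $O(U/(\log U)^2)$ possibilities for $p$.

In case~(ii) we have $p^2A_0=jb_0$, where $b_0$ generates $\cB^*$. By~\eqref{eq:L},
$$
1\le j\le\frac{401U^9}{L_0Q}=\frac{401U^2}{\log U}<p^2 .
$$
Hence $p\mid b_0$, and there are $O(1)$ possibilities for $p$.

In both cases only $O(U/(\log U)^2)$ primes in $(U,2U]$ lie outside $\cP$. The result follows from the prime number theorem.
\end{proof}

Two different primes together impose a much stronger condition.

\begin{lemma}\label{lem:two}
Let $p,p'\in(U,2U]$ be distinct. There are $O(E/U)$ integers $z$ with $pz\in\cA_p$ and $p'z\in\cA_{p'}$.
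\end{lemma}

\begin{proof}
For such $z$ we have $|z|\le100U^6$, and there are integers $a,a'$ with
$$
|\gamma zp^3-a|\le U^{-6},\qquad |\gamma zp'^3-a'|\le U^{-6}.
$$
Then $|ap'^3-a'p^3|\le16U^{-3}<1$, so $ap'^3=a'p^3$ and $p^3\mid a$. Dividing the first inequality by $p^3$, we get $\|\gamma z\|\le U^{-9}$. By Lemma~\ref{lem:Bohr},
$$
\#\cB\left(\gamma;\,100U^6,\,U^{-9}\right)\ll1+U^6/Q\ll E/U . \qedhere
$$
\end{proof}

\subsection{A spacing problem}
Let $\cN$ be the number of solutions of the system
\begin{equation}\label{eq:system}
\begin{split}
\left\|\gamma\left(wp^3-w'p'^3\right)\right\|&\le 2M^{-3},\\
\left\|\gamma\left(wp^2r-w'p'^2r'\right)\right\|&\le 2M^{-2}
\end{split}
\end{equation}
in primes $p,p'\in\cP$ and integers $1\le w,w'\le N^2$, $|r|,|r'|\le18N$.

\begin{lemma}\label{lem:spacing}
We have $\cN\le U^{16+o(1)}/Q$.
\end{lemma}

For $Q=N^2$ this bound is $U^{10+o(1)}$, which is the size of the diagonal contribution.

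\begin{proof}
For fixed $p,p',r,r'$ the system~\eqref{eq:system} is linear in $w,w'$. We apply Lemma~\ref{lem:dual} with $X=U^6$, $K_1=M^3$ and $K_2=M^2$. The dual conditions are
$$
\left\|\gamma p^2(m_1p+m_2r)\right\|\le U^{-6},\qquad
\left\|\gamma p'^2(m_1p'+m_2r')\right\|\le U^{-6}.
$$
Since $M\le2U^2$, both $|m_1p+m_2r|$ and $|m_1p'+m_2r'|$ are at most $100U^7$. Therefore
\begin{equation}\label{eq:NM}
\cN\ll U^{12}M^{-5}\cM\le U^2\cM,
\end{equation}
where $\cM$ is the number of tuples $(p,p',r,r',m_1,m_2)$ with
$$
p,p'\in\cP,\qquad |r|,|r'|\le18U^3,\qquad |m_1|\le M^3,\qquad |m_2|\le M^2,
$$
for which
$$
A=m_1p+m_2r\in\cA_p,\qquad A'=m_1p'+m_2r'\in\cA_{p'} .
$$
We claim that
\begin{equation}\label{eq:M}
\cM\le U^{7+o(1)}E .
\end{equation}
By~\eqref{eq:param} and~\eqref{eq:NM}, this proves the lemma.

Recall that $\#\cA_p\le U^{o(1)}E$ for $p\in\cP$. Put $k=p'r-pr'$, so that
\begin{equation}\label{eq:elim}
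p'A-pA'=m_2k .
\end{equation}
Note that $m_1$ is determined by $p,A,m_2,r$. We consider three cases.

\smallskip
\emph{Case 1: $m_2k\ne0$.} Once $p,p',A,A'$ are chosen, \eqref{eq:elim} and the divisor bound leave $U^{o(1)}$ possibilities for $(m_2,k)$.

If $p\ne p'$, there are at most $U^{2+o(1)}E^2$ choices of $p,p',A,A'$, and the equation $p'r-pr'=k$ has $O(U^2)$ solutions $(r,r')$. If $p=p'$, there are at most $U^{1+o(1)}E^2$ choices of $p,A,A'$, and the equation has $O(U^3)$ solutions. As $E\le U^3$, the total is at most
$$
U^{4+o(1)}E^2\le U^{7+o(1)}E .
$$

\smallskip
\emph{Case 2: $m_2=0$.} There are $O(U^6)$ pairs $(r,r')$, and the remaining conditions are $pm_1\in\cA_p$ and $p'm_1\in\cA_{p'}$. For $p=p'$ they hold for at most $U^{1+o(1)}E$ pairs $(p,m_1)$. For $p\ne p'$, by Lemma~\ref{lem:two}, they hold for $O(U^2\cdot E/U)$ triples $(p,p',m_1)$. The total is at most $U^{7+o(1)}E$.

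\smallskip
\emph{Case 3: $k=0$.} Suppose first that $p=p'$, so that $r=r'$. There are at most $U^{1+o(1)}E$ choices of $(p,A)$, and we must have
$$
m_2r\equiv A\pmod p .
$$
Each of the $O(U^4)$ values of $m_2$ with $p\nmid m_2$ allows $O(U^2)$ values of $r$. Each of the $O(U^3)$ values of $m_2$ with $p\mid m_2$ allows $O(U^3)$ values of $r$. So there are $O(U^6)$ pairs $(m_2,r)$, and the contribution is at most $U^{7+o(1)}E$.

Now suppose that $p\ne p'$. Then $(r,r')=(tp,tp')$ with an integer $t\ll U^2$. Writing $z=m_1+m_2t$, we have $A=pz$ and $A'=p'z$. There are $O(U^2)$ choices of $(p,p')$, $O(U^2)$ choices of $t$, $O(U^4)$ choices of $m_2$ and, by Lemma~\ref{lem:two}, $O(E/U)$ choices of $z$. These determine the tuple, so the contribution is $O(U^7E)$.

\smallskip
The three cases cover all tuples, and~\eqref{eq:M} follows.
\end{proof}

\section{Proofs of exponential sum bounds}

\subsection{Proof of Theorem~\ref{thm:cubic}}
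We keep the notation of Section~\ref{sec:primes}. For each $w\le N^2$ choose a polynomial
$$
F_w(x)=w\gamma x^3+y_2(w)x^2+y_1(w)x
$$
for which
$$
T(w\gamma;N)=\left|\sum_{n=1}^N\e(F_w(n))\right| .
$$

Let $p\in\cP$. Since $pM\le3N$, every $n\in[1,N]$ has exactly $M$ representations $n=r+pm$ with $|r|\le3N$ and $1\le m\le M$. Hence
$$
M\sum_{n=1}^N\e(F_w(n))=\sum_{|r|\le3N}\ \sum_{\substack{1\le m\le M\\ 1\le r+pm\le N}}\e\bigl(F_w(r+pm)\bigr).
$$
The inner sum runs over an interval. The coefficients of $m^2$ and $m^3$ in $F_w(r+pm)$ form the point
$$
\boldsymbol\xi(w,p,r)=\left(3\gamma wp^2r+p^2y_2(w),\ \gamma wp^3\right)\in\T_2 .
$$
We apply Lemma~\ref{lem:completion} and sum over $w\le N^2$ and $p\in\cP$. This gives
\begin{equation}\label{eq:amplify}
M\,\#\cP\sum_{w=1}^{N^2}T(w\gamma;N)\ll\log M\sum_{\cR\in\fR}\nu(\cR)V_\cR,
\end{equation}
where $\nu(\cR)$ is the number of triples $(w,p,r)$ with $\boldsymbol\xi(w,p,r)\in\cR$. Counting all triples, we have
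\begin{equation}\label{eq:first}
\sum_{\cR\in\fR}\nu(\cR)\ll N^2\cdot U\cdot N=U^{10}.
\end{equation}

The sum of $\nu(\cR)^2$ counts pairs of triples $(w,p,r)$ and $(w',p',r')$ whose points lie in the same box. Such a pair satisfies the first inequality of~\eqref{eq:system}, and also
\begin{equation}\label{eq:inhom}
\left\|3\gamma\left(wp^2r-w'p'^2r'\right)+p^2y_2(w)-p'^2y_2(w')\right\|\le M^{-2}.
\end{equation}
Fix $w,p,w',p'$ for which~\eqref{eq:inhom} has a solution $(r_0,r_0')$. If $(r,r')$ is any solution, then subtraction shows that the pair
$$
\bigl(3(r-r_0),\,3(r'-r_0')\bigr)
$$
satisfies the second inequality of~\eqref{eq:system}. Its entries are at most $18N$ in absolute value, and different solutions give different pairs. Thus the unknown numbers $y_2(w)$ disappear, and Lemma~\ref{lem:spacing} yields
\begin{equation}\label{eq:second}
\sum_{\cR\in\fR}\nu(\cR)^2\le\cN\le U^{16+o(1)}/Q .
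\end{equation}

By the H\"older inequality,
$$
\sum_{\cR\in\fR}\nu(\cR)V_\cR\le
\left(\sum_{\cR\in\fR}\nu(\cR)\right)^{5/6}
\left(\sum_{\cR\in\fR}\nu(\cR)^2\right)^{1/12}
\left(\sum_{\cR\in\fR}V_\cR^{12}\right)^{1/12}.
$$
By~\eqref{eq:first}, \eqref{eq:second} and Lemma~\ref{lem:boxes}, the right side is at most
$$
U^{25/3}\cdot U^{4/3+o(1)}Q^{-1/12}\cdot M .
$$
We insert this in~\eqref{eq:amplify} and use Lemma~\ref{lem:primes}, obtaining
$$
\sum_{w=1}^{N^2}T(w\gamma;N)\le U^{26/3+o(1)}Q^{-1/12}=N^{26/9+o(1)}Q^{-1/12}.
$$
This completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:general}}
We prove a slightly more general statement: if $H(u_5;N)\ge N^{3/2}$, then
\begin{equation}\label{eq:main}
|S_5(\vu;N)|\le N^{35/36+o(1)}\min\left\{H(u_5;N),\,N^2\right\}^{-1/48}.
\end{equation}
By~\eqref{eq:Hq}, this implies the theorem.

Let $P(x)=u_1x+\ldots+u_5x^5$, and put
$$
P_{h,k}(x)=P(x+h+k)-P(x+h)-P(x+k)+P(x).
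$$
This is a polynomial of degree at most three, in which the coefficient of $x^3$ is $hk\gamma$ with $\gamma=20u_5$. Two steps of Weyl differencing, see~\cite[Lemma~2.3]{Vau}, give
$$
|S_5(\vu;N)|^4\le2N\sum_{|h|,|k|<N}\left|\sum_{n\in I_{h,k}}\e(P_{h,k}(n))\right|
$$
for some intervals $I_{h,k}\subseteq[1,N]$.

The terms with $hk=0$ contribute $O(N^3)$. For the other terms, Lemma~\ref{lem:completion} and complex conjugation show that the inner sum is $O(T(|hk|\gamma;N)\log N)$. By the divisor bound, each value $w=|hk|$ occurs at most $N^{o(1)}$ times. Hence
\begin{equation}\label{eq:diff}
|S_5(\vu;N)|^4\ll N^3+N^{1+o(1)}\sum_{w=1}^{N^2}T(w\gamma;N).
\end{equation}

For every $b\in\N$ we have
$$
H(u_5;N)\le20b+N^5\|20bu_5\|\le20\left(b+N^5\|b\gamma\|\right),
$$
so $H(\gamma;N)\ge H(u_5;N)/20$. Theorem~\ref{thm:cubic} therefore applies with
$$
Q=\min\left\{H(u_5;N)/20,\,N^2\right\}\ge N^{4/3}.
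$$
Now~\eqref{eq:diff} gives
$$
|S_5(\vu;N)|^4\ll N^3+N^{35/9+o(1)}Q^{-1/12}.
$$
The second term dominates because $Q\le N^2$, and~\eqref{eq:main} follows. \qed

\subsection{Proof of Theorem~\ref{thm:monomial}}
We use the classical major arc estimate~\cite[Theorem~4.1 and Lemma~4.6]{Vau}. It states that if $\gcd(a,b)=1$ and $\beta=\alpha-a/b$ satisfies $|\beta|\le1/2$, then
\begin{equation}\label{eq:major}
\sum_{n=1}^N\e(\alpha n^5)\ll\frac{N}{\bigl(b(1+N^5|\beta|)\bigr)^{1/5}}+b^{o(1)}\bigl(b(1+N^5|\beta|)\bigr)^{1/2}.
\end{equation}

Write $H=H(\alpha;N)$, and suppose first that $H\le N^{28/15}$. Let $b$ attain the minimum in the definition of $H$, and let $a$ be an integer nearest to $b\alpha$. Then $\gcd(a,b)=1$ by minimality, and $b(1+N^5|\beta|)=H$. So~\eqref{eq:major} gives the bound
$$
O\left(NH^{-1/5}+N^{14/15+o(1)}\right).
$$

If $H>N^{28/15}$, then by~\eqref{eq:main} the sum is at most
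$$
N^{35/36-28/720+o(1)}=N^{14/15+o(1)} .
$$

This proves the first assertion. The second follows from~\eqref{eq:Hq}, since $H^{-1/5}\le H^{-1/15}$. \qed

\section{Proofs of the results on distribution modulo one}

\subsection{Preliminaries}
We use two standard links between fractional parts and exponential sums. The first is~\cite[Theorem~2.2]{Baker-book}. The second is the Erd\H os--Tur\'an inequality, see~\cite[Theorem~1.21]{DrTi}.

\begin{lemma}\label{lem:small}
Let $G\in\N$. If $x_1,\ldots,x_J\in\R$ satisfy $\|x_j\|\ge1/G$ for all $j$, then
$$
\sum_{g=1}^G\left|\sum_{j=1}^J\e(gx_j)\right|\ge J/6 .
$$
\end{lemma}

\begin{lemma}\label{lem:ET}
For every $G\in\N$, the discrepancy of $x_1,\ldots,x_N$ satisfies
$$
D_N\ll\frac NG+\sum_{g=1}^G\frac1g\left|\sum_{n=1}^N\e(gx_n)\right| .
$$
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:frac}}
The deduction follows the usual pattern, as in~\cite{Baker-frac}. Fix a small $\eps>0$, put $G=\lfloor N^{s/15-\eps}\rfloor$, and let $N$ be large in terms of $\eps$. Suppose that the minimum in the theorem is at least $1/G$.

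We apply Lemma~\ref{lem:small} to the $N^s$ values of the form with $1\le n_1,\ldots,n_s\le N$. This gives
$$
\sum_{g=1}^G\prod_{i=1}^s\left|\sum_{n=1}^N\e(g\beta_in^5)\right|\ge N^s/6 .
$$
So there are $g\le G$ and $i\le s$ with
$$
\left|\sum_{n=1}^N\e(g\beta_in^5)\right|\gg NG^{-1/s}\ge N^{14/15+\eps/s}.
$$
Theorem~\ref{thm:monomial} now shows that $H(g\beta_i;N)\ll G^{5/s}$. Thus for some $b\in\N$ we have
$$
b\ll G^{5/s},\qquad \|bg\beta_i\|\ll G^{5/s}N^{-5}.
$$

Put $n=bg$. Since $s\le10$, we have $n\ll G^{1+5/s}\le N^{1-\eps}$, and
$$
\|\beta_in^5\|\le n^4\|n\beta_i\|\ll G^{-1}\left(G^{1+5/s}/N\right)^5\le G^{-1}N^{-5\eps}.
$$
Taking $n_i=n$ and all other variables equal to zero, we obtain a contradiction. As $\eps$ is arbitrary, the theorem follows. \qed

\subsection{Proof of Theorem~\ref{thm:discr}}
Let $G=\lfloor N^{5/72}\rfloor$ and $1\le g\le G$. For $b\le N^2$ we have $bg\le N^{9/4}$, so the hypothesis gives
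$$
N^5\|bgu_5\|\ge cN^2 .
$$
Hence $H(gu_5;N)\ge\min\{1,c\}N^2$.

Let $P(x)=u_1x+\ldots+u_5x^5$. For every $K$, the polynomial $gP(K+x)$ has leading coefficient $gu_5$, and its constant term does not affect the modulus of the exponential sum. So~\eqref{eq:main} yields
$$
\left|\sum_{n=1}^N\e(gP(K+n))\right|\le N^{67/72+o(1)},
$$
uniformly in $g$, $K$ and $u_1,\ldots,u_4$. The result follows from Lemma~\ref{lem:ET}. \qed

\section{Comments}

\subsection{The remaining denominators}
For general quintic polynomials we do not improve~\eqref{eq:Weyl} outside the range $N^{5/3}<q<N^{10/3}$. If $u_5=a/q$, then the multiples $w\gamma$ take at most $q$ values modulo one. For $q\le N^{5/3}$ our construction is then guaranteed to reach only about $qN^{4/3}\le N^3$ boxes. For monomials this range is covered by~\eqref{eq:major}. In general one would have to use the lower coefficients of $P_{h,k}$, which Theorem~\ref{thm:cubic} discards.

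\subsection{Degrees three and four}
Our method does not improve Weyl's exponents for $d=3$ and $d=4$. A quartic becomes a cubic after one differencing step, so only $N$ multiples of the leading coefficient are available. At the size $N^{7/8}$ of Weyl's bound, the progressions must have length at least $N^{1/2}$ if the bias is to exceed square root cancellation. This yields about $N^{5/2}$ cubics, while more than $N^3$ are needed. These are now the only degrees $d\ge3$ in which Weyl's exponent is the best known for all $q$ near $N^{d/2}$.

\subsection{Further possible extensions}
When $Q=N^2$, Lemma~\ref{lem:spacing} is optimal up to a factor $N^{o(1)}$, so a better exponent requires a new input. One possibility is to separate the cubics by their linear coefficients as well. An optimal spacing estimate in all three coefficients would allow progressions of length about $N^{4/7}$ and would replace $5/72$ by $1/14$. The resulting counting problem is no longer linear in $w$, and we have not solved it.

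\end{document}
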